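\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\XX{\mathcal{X}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\PP{\mathcal{P}}
\def\one{\mathbf{1}}
\def\zz{\mathbf{z}}
\def\sa{\mathsf{a}}
\def\Bad{\mathrm{Bad}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\tr{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1 \rangle}

\begin{document}

\title[Fourier Dimension of Badly Approximable Matrices]{The Fourier Dimension of Badly Approximable Square and Nearly Square Matrices}
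\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the set of badly approximable $n \times n$ matrices has Fourier dimension exactly $n$ for every sufficiently large $n$. More generally, the badly approximable $m \times n$ matrices have Fourier dimension $2mn/(m+n)$ whenever $m$ and $n$ are large and within a factor $11/10$ of each other.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $E \subseteq \RR^D$. Its Fourier dimension $\dim_F E$ is the supremum of those $\beta \in [0,D]$ for which some Borel probability measure $\mu$ with support inside $E$ satisfies
$$
|\widehat{\mu}(\xi)| \ll |\xi|^{-\beta/2}.
$$
For Borel sets it never exceeds the Hausdorff dimension $\dim_H E$. Sets for which the two agree are called Salem sets.

Kaufman brought Fourier dimension into Diophantine approximation with two theorems. The $\tau$-well-approximable numbers form a Salem set \cite{K81}, and the badly approximable numbers have positive Fourier dimension \cite{K80}. The first theorem has grown into an exact formula of great generality, due to Cai and Hambrook \cite{CH}. The second has led to better exponents, but not to exact values.

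There is a structural reason for this. A well-approximable point has to satisfy a condition only along a sparse sequence of scales. So a measure on such points can be built from factors whose frequencies hardly interact. A badly approximable point has to satisfy a condition at every scale. The Fourier coefficient at $\xi$ then involves about $\log|\xi|$ factors, all of which interact. In this paper we estimate such products, with the optimal exponent, for large matrices that are square or nearly so.

\subsection{Definition of Badly Approximable Matrices}

We identify $\RR^{mn}$ with the space of real $m \times n$ matrices, so that $\xi \cdot x = \tr(\xi^T x)$. We write $|\cdot|$ for the max norm, $\br{\xi} = 1+|\xi|$, and $e(t) = \exp(2\pi \mathrm{i} t)$. Throughout,
$$
d = m+n, \qquad s = \frac{mn}{m+n}.
$$
The set $\Bad(m,n)$ of badly approximable matrices consists of those $x \in \RR^{mn}$ for which there is a $c>0$ with
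$$
|xq-p| \geq c|q|^{-n/m} \quad \text{for all } p \in \ZZ^m,\ q \in \ZZ^n \setminus\{0\}.
$$
It is a Lebesgue null set, by the divergence half of the Khintchine--Groshev theorem.

Let $G = \SL_d(\RR)$ and $\Gamma = \SL_d(\ZZ)$. Let $\XX = G/\Gamma$ be the space of unimodular lattices, with its invariant probability measure. Put
$$
u_x = \begin{pmatrix} I_m & x \\ 0 & I_n \end{pmatrix}, \qquad
a_N = \begin{pmatrix} N^{n/d} I_m & 0 \\ 0 & N^{-m/d} I_n \end{pmatrix},
$$
so that $a_N u_x a_N^{-1} = u_{Nx}$. Dani \cite{Dani} showed that $x \in \Bad(m,n)$ if and only if $\{a_N u_x \ZZ^d : N \geq 1\}$ is relatively compact in $\XX$.

\subsection{Previous Results}

Let $E(\Psi)$ be the set of $x \in \RR^{mn}$ such that $|xq-p| < \Psi(q)$ has infinitely many integer solutions. When $\sum_q \Psi(q)^m$ converges, Cai and Hambrook \cite{CH} proved that
\begin{equation}\label{CH-formula}
\dim_F E(\Psi) = \min\{2s(\Psi), mn\}, \qquad
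s(\Psi) = \inf\Big\{ t \geq 0 : \sum_{q \neq 0} (\Psi(q)/|q|)^t < \infty \Big\}.
\end{equation}
Their theorem also allows an inhomogeneous shift, and it extends work of Hambrook \cite{H} and of Hambrook and Yu \cite{HY}. For exactly approximable matrices, see He, Li and Wang \cite{HLW}.

Schmidt \cite{Sch} proved that $\dim_H \Bad(m,n) = mn$. Queff\'elec and Ramar\'e \cite{QR} refined the method of \cite{K80}, and their exponent gives
$$
\dim_F \Bad(1,1) \geq 2/9.
$$
The method was developed further by Jordan and Sahlsten \cite{JS} for Gibbs measures, and by Lequen and Sahlsten \cite{LS} for Patterson--Sullivan measures. Whether $\Bad(1,1)$ is a Salem set is an open question (see \cite{H}). In the other direction, Hambrook and Yu \cite{HY} proved that
$$
\dim_F \Bad(m,1) \leq \frac{2m}{m+1}.
$$
We know of no pair $(m,n)$ for which the value of $\dim_F \Bad(m,n)$ has been published.

\subsection{Main Theorem}

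\begin{theorem}\label{main}
There is an absolute constant $m_0$ with the following property. If $\min\{m,n\} \geq m_0$ and $\max\{m,n\} \leq \frac{11}{10}\min\{m,n\}$, then
$$
\dim_F \Bad(m,n) = \frac{2mn}{m+n}.
$$
In particular, $\dim_F \Bad(n,n) = n$ for all $n \geq m_0$.
\end{theorem}

Note that $s = s(\Psi)$ for $\Psi(q) = |q|^{-n/m}$. So at the critical exponent, where $E(\Psi)$ has full measure, the expression in \eqref{CH-formula} gives the Fourier dimension of the badly approximable set instead.

\begin{remark}
The theorem remains true if Fourier dimension is defined with measures satisfying $\mu(E)=1$. The constant $m_0$ is effective but very large, and we have not tried to optimize it or the ratio $11/10$. In particular, we do not settle the case $m=n=1$. See Section \ref{sec-remaining}.
\end{remark}

Theorem \ref{main} is the combination of the next two propositions.

\begin{prop}\label{upper}
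Let $m,n \geq 1$. If $\mu$ is a probability measure on $\RR^{mn}$ with $|\widehat{\mu}(\xi)| \ll |\xi|^{-s'}$ for some $s'>s$, then $\mu(\Bad(m,n)) = 0$.
\end{prop}

\begin{prop}\label{lower}
Let $m,n$ be as in Theorem \ref{main} and let $\epsilon>0$. There is a probability measure $\mu$, supported on a compact subset of $\Bad(m,n)$, with $|\widehat{\mu}(\xi)| \ll |\xi|^{-s+\epsilon}$.
\end{prop}

Proposition \ref{upper} is a variant of the argument of \cite{HY}, and its proof is short. Proposition \ref{lower} is deduced from the following equidistribution theorem. An element $X$ of the Lie algebra of $G$ acts on functions on $\XX$ by $XF(\Lambda) = \frac{d}{dt}F(e^{tX}\Lambda)|_{t=0}$. A \emph{derivative} is a product of such operators, possibly empty. A set $\mathcal{F}$ of smooth real functions on $\XX$ is a \emph{bounded family} if $\sup_{f \in \mathcal{F}} \|\DD f\|_\infty < \infty$ for every derivative $\DD$.

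\begin{theorem}\label{equi}
Let $m,n$ be as in Theorem \ref{main}, let $\mathcal{F}$ be a bounded family, and let $\eta>0$. There is a constant $C$ such that, for all $R \geq 2$, $k \geq 1$, $f_1,\ldots,f_k \in \mathcal{F}$ and $\xi \in \ZZ^{mn}$,
\begin{equation}\label{equi-eq}
\Big| \int_{[0,1]^{mn}} \prod_{j=1}^k f_j(a_{R^j} u_x \ZZ^d)\, e(-\xi \cdot x)\, dx \Big| \ll C^k R^{\eta k} \br{\xi}^{-s}.
\end{equation}
The implied constant may depend on $R$, but $C$ does not.
\end{theorem}

The exponent $s$ cannot be increased, since the deduction of Proposition \ref{lower} would then contradict Proposition \ref{upper}. Effective multiple equidistribution with a character twist was studied by Bj\"orklund and Gorodnik \cite{BG}, for a fixed number of factors and without an optimal rate.

Here is an outline of the proof of Theorem \ref{equi}. Let $N = |\xi|$ and $m \leq n$. A Cauchy--Schwarz and stationary phase argument in the spirit of \cite{K80} gives roughly $N^{-m/2}$. This falls short of $N^{-s}$, and the worst frequencies are those close to rank one. The shortfall has a cause: Siegel transforms have coefficients as large as $N^{-s}$ at rank one frequencies, so an estimate that includes them can afford no loss at all.

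The key idea is to remove the Siegel transforms, and to do so again after \emph{each} multiplication by a factor $f_j$, since each multiplication creates new ones. The removed terms have explicit Fourier coefficients. We bound them by counting rank one integer matrices and applying \eqref{equi-eq} to a shorter product. For what remains, we show that the energy near rank one frequencies shrinks by a fixed power of $R^m$ at every step. This comes from a Hardy inequality for $m-1$ commuting copies of $\SL_2(\RR)$, used in a norm modelled on the anisotropic norms of hyperbolic dynamics \cite{GL}. With this gain, Cauchy--Schwarz beats $N^{-s}$.

\section{The Remaining Cases}\label{sec-remaining}

The ratio of $m$ and $n$ matters in two places. Our bound for the remainder is $N^{-0.529m}$, which beats $N^{-s}$ only if $n$ is close to $m$. Also, we control the projection onto Siegel transforms only on $L^{5/2}$, so Lemma \ref{coeff} gives the exponent $s$ only if $n/d$ is near $1/2$.

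For $m=n=1$ the obstacle is more serious. Taking $f_1 = \cdots = f_{k-1} = 1$ and $f_k$ a Hecke--Maass cusp form, \eqref{equi-eq} would imply the Ramanujan--Petersson conjecture for $\SL_2(\ZZ)$. This does not rule out other constructions of measures.

\begin{problem}
Is $\dim_F \Bad(m,n) = 2mn/(m+n)$ for all $m,n \geq 1$?
\end{problem}

\section{Proof of Proposition \ref{upper}}

\subsection{Lattice Counting Lemma}

For a function $\phi$ on $\RR^m \times \RR^n$, define the partial Fourier transform
$$
\widetilde{\phi}(\ell,q) = \int_{\RR^m} \phi(v,q) e(-\ell \cdot v)\,dv.
$$
If $\phi \in C_c^\infty(\RR^d)$, Poisson summation in the first variable gives
\begin{equation}\label{poisson}
\sum_{v \in a_N u_x \ZZ^d} \phi(v) = N^{-s} \sum_{\ell \in \ZZ^m} \sum_{q \in \ZZ^n} \widetilde{\phi}(N^{-n/d}\ell, N^{-m/d}q)\, e(\ell q^T \cdot x).
\end{equation}
Let $n_r(\Lambda)$ be the number of non-zero $v \in \Lambda$ with $|v| \leq r$.

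\begin{lemma}\label{counting}
Let $\nu$ be a finite positive measure with $|\widehat{\nu}(\xi)| \ll |\xi|^{-s'}$, where $s'>s$. For every $r>0$,
$$
\lim_{N \to \infty} \int n_r(a_N u_x \ZZ^d)\,d\nu(x) = (2r)^d\, \nu(\RR^{mn}).
$$
\end{lemma}

\begin{proof}
We may assume $s' < \min\{m,n\}$. For large $N$, the terms with $q=0$ in \eqref{poisson} add up to $\phi(0)$. Remove them and integrate against $\nu$. The terms with $\ell = 0$ form a Riemann sum that tends to $\nu(\RR^{mn}) \int \phi$. The other terms contribute
$$
\ll N^{-s} \sum_{\ell \neq 0} |\ell|^{-s'} \br{N^{-n/d}\ell}^{-m} \sum_{0<|q| \ll N^{m/d}} |q|^{-s'} \ll N^{s-s'}.
$$
Now approximate the indicator function of $[-r,r]^d$ from above and below by functions $\phi$.
\end{proof}

\subsection{Density Argument}

Fix $0<r<1/d$. The vectors of norm at most $r$ in a unimodular lattice lie in a hyperplane. For $T \geq 1$, they can therefore be covered by $C T^{d-1}$ sets of diameter $r/T$, where $C \geq 1$ depends only on $d$. Hence
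$$
n_r \leq C T^{d-1} \big( \one_{\{n_r>0\}} + n_{r/T} \big).
$$
Let $A_N = \{x : n_r(a_N u_x \ZZ^d) > 0\}$, and let $0 \leq \psi \in C_c^\infty(\RR^{mn})$. The measure $\psi\mu$ has the same Fourier decay as $\mu$. Integrate the last inequality against it, take $T = 2C$, and apply Lemma \ref{counting}. This gives
$$
\liminf_{N \to \infty} \int_{A_N} \psi\,d\mu \geq c \int \psi\,d\mu,
$$
with $c>0$ independent of $\psi$. By density, the same holds for every non-negative $\psi \in L^1(\mu)$. Take $\psi$ to be the indicator function of the closed-under-no-return set $B_r = \{x : x \notin A_N \text{ for all integers } N \geq 1\}$. We get $\mu(B_r) = 0$. Since $\Bad(m,n) \subseteq \bigcup_{i>d} B_{1/i}$, this proves Proposition \ref{upper}.

\section{Proof of Proposition \ref{lower}}

\subsection{Preliminaries}

By Khintchine's transference principle, transposition maps $\Bad(m,n)$ onto $\Bad(n,m)$. In the same way, passing to dual lattices exchanges $m$ and $n$ in Theorem \ref{equi}. So we assume $m_0 \leq m \leq n \leq 1.1m$. Then
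\begin{equation}\label{s-bounds}
m/2 \leq s \leq \min\{d/4,\ 0.524m\}, \qquad 1/2 \leq n/d \leq 0.524.
\end{equation}

The singular values of a matrix or linear map $T$ are $\sigma_1(T) \geq \sigma_2(T) \geq \cdots$. We write $\|\cdot\|$ for the norm of $L^2(\XX)$. The letter $C$ denotes constants that may change from line to line, but \emph{never depend on $R$, $k$ or $\xi$}. Constants implied by $\ll$ and $O(\cdot)$ may depend on $R$, but not on $k$ or $\xi$.

Let $P \subset G$ be the group of lower block triangular matrices, with diagonal blocks of sizes $m$ and $n$. Let $G_0 \subset P$ be the block diagonal subgroup. Fix a basis of the Lie algebra of $G$ consisting of diagonal matrices and matrix units $E_{ab}$, $a \neq b$. A \emph{$P$-derivative} is a product of basis elements tangent to $P$, and a \emph{$G_0$-derivative} is defined likewise.

Put $\sa F(\Lambda) = F(a_R \Lambda)$. For a basis element $X$ we have $X \sa = R^{\iota} \sa X$, where $\iota = 1, 0, -1$ according as $X$ is in the upper right block, the diagonal blocks, or the lower left block.

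By Stone's theorem, there is a matrix $\zz = (\zz_{ab})$ of commuting self-adjoint operators on $L^2(\XX)$ such that $F(u_y \,\cdot\,) = e(\zz \cdot y)F$. We call the points of its joint spectrum frequencies. For bounded Borel functions $\omega$ on $\RR^{mn}$,
\begin{equation}\label{dilate}
\omega(\zz)\, \sa = \sa\, \omega(R\zz).
\end{equation}

\begin{lemma}\label{mult}
Let $\omega_1,\omega_2 \geq 0$ be bounded Borel functions with $\omega_1(\zeta) \leq \br{\zeta-\zeta'}^A \omega_2(\zeta')$ for all $\zeta,\zeta'$. If $f$ lies in a bounded family, then $\|\omega_1(\zz) (fF)\| \leq C \|\omega_2(\zz) F\|$, where $C$ depends only on $A$ and the family.
\end{lemma}

\begin{proof}
Let $Q,Q'$ be unit cubes at distance $\Delta \geq 1$. Choose a Schwartz function $\rho$ such that $\widehat{\rho}$ equals $1$ near $0$ and is supported in $|\zeta| \leq 1/4$. Put $f'(\Lambda) = \int \rho(y) f(u_{y/\Delta}\Lambda)\,dy$. Multiplication by $f'$ moves frequencies by at most $\Delta/4$, so $\one_Q(\zz) f' \one_{Q'}(\zz) = 0$. By Taylor's theorem, $\|f-f'\|_\infty \leq C_B \Delta^{-B}$ for every $B$. Hence $\one_Q(\zz) f \one_{Q'}(\zz)$ has norm at most $C_B \Delta^{-B}$. Now apply Schur's test to a tiling by unit cubes.
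\end{proof}

\subsection{Siegel Projection Lemma}

For an even function $\phi \in C_c^\infty(\RR^d \setminus \{0\})$, define
$$
\EE\phi(\Lambda) = \sum_{v \in \Lambda \setminus\{0\}} \phi(v) - \int \phi, \qquad
\EE_0\phi(\Lambda) = \sum_{v \in \Lambda \text{ primitive}} \phi(v) - c_d \int \phi,
$$
where $1/c_d = \sum_{i \geq 1} i^{-d}$. By Siegel's mean value formula, $\EE_0$ is bounded from $L^1$ to $L^1$. Rogers' formula \cite{Rogers} says that $\|\EE_0\phi\|^2 = 2c_d\|\phi\|_2^2$. Also $\EE = \EE_0 \mathcal{Z}$, where $\mathcal{Z}\phi(v) = \sum_{i \geq 1} \phi(iv)$. By M\"obius inversion, $\mathcal{Z}$ is invertible on $L^2$ and on $L^{5/2}$.

So $\EE$ extends to a $G$-equivariant isomorphism from the even functions in $L^2(\RR^d)$ onto a closed subspace $\HH_1 \subset L^2(\XX)$. Write
$$
L^2(\XX) = \HH_0 \oplus \HH_1 \oplus \HH_2,
$$
where $\HH_0$ is the space of constants and the sum is orthogonal. Let $\Pi$ be the orthogonal projection onto $\HH_0 \oplus \HH_1$. It commutes with $G$.

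We use the following facts about automorphic forms.
\begin{enumerate}[(A)]
\item (Langlands \cite{L}, M{\oe}glin--Waldspurger \cite{MW}.) Under $G$ and the Hecke operators, $L^2(\XX)$ decomposes as a direct integral over the automorphic representations
$$
\pi = \mathrm{Speh}(\pi_1,b_1) \times \cdots \times \mathrm{Speh}(\pi_r,b_r).
$$
Here $\pi_i$ is a unitary cuspidal representation of $\GL_{d_i}$, unramified at every prime, and $\sum b_i d_i = d$. Put $b = \max b_i$. The part with $b=d$ is $\HH_0$. The part with $b = d-1$ is spanned by the Eisenstein series induced from characters of $\GL_{d-1} \times \GL_1$. These are sums over primitive vectors, and this part is $\HH_1$.
\item (Jacquet--Shalika \cite{JSh}.) The Satake parameters of $\pi_i$ at $p$ have modulus at most $p^{1/2}$, and modulus $1$ if $d_i=1$. Those of $\mathrm{Speh}(\pi_i,b_i)$ are their multiples by $p^{(b_i-1)/2}, p^{(b_i-3)/2}, \ldots, p^{(1-b_i)/2}$.
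\item (Scaramuzzi \cite{Sca}, Gourevitch--Sahi \cite[Section 1]{GS}.) In the real component of $\pi$, the spectral measure of $\{u_y\}$ is carried by the matrices of rank $\min\{m, d-b\}$. Indeed, the associated partition of this component is the transpose of $(b_1^{d_1},\ldots,b_r^{d_r})$, so it has length $b$.
\end{enumerate}

\begin{lemma}\label{projection}\hspace{1pt}
\begin{enumerate}[(a)]
\item $\Pi$ is bounded on $L^{5/2}(\XX)$.
\item The operators $\zz_{11}$ and $\zz_{11}\zz_{22} - \zz_{12}\zz_{21}$ have trivial kernel on $\HH_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p$ be a prime, and let $T_p$ average over the sublattices of index $p$, rescaled to covolume one. Both $T_p$ and $T_p^*$ are contractions on $L^\infty$. On a representation with Satake parameters $\alpha_i$, the operator $T_p$ acts by
$$
p^{(d-1)/2}\, \frac{\alpha_1 + \cdots + \alpha_d}{1+p+\cdots+p^{d-1}}.
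$$
By (A) and (B), the modulus of this number is $p^{-1/2}(1+O(1/p))$ on $\HH_1$. On $\HH_2$ it is $O(1/p)$, because there $|\alpha_i| \leq p^{(d-3)/2}$.

Let $SF = p\,T_p^*T_p(F - \int F)$. The spectrum of $S$ is within $C/p$ of $1$ on $\HH_1$, and within $C/p$ of $0$ on $\HH_0 \oplus \HH_2$. Here $C$ is independent of $p$. Put
$$
S_r = \sum_{i=r+1}^{2r} \binom{2r}{i} S^i (1-S)^{2r-i}.
$$
On $L^2$, the operator $S_r$ is within $(C/p)^r$ of the projection onto $\HH_1$. On $L^\infty$, its norm is at most $(Cp)^{2r}$. By the Riesz--Thorin theorem, $S_{r+1}-S_r$ has norm at most $2(C/p)^{4r/5}(Cp)^{(2r+2)/5}$ on $L^{5/2}$. For a fixed large $p$, this is summable in $r$.

(b) By (A) and (C), the spectral measure of $\zz$ on $\HH_2$ is carried by matrices of rank at least $2$. It is quasi-invariant under $G_0$, whose orbits are open in the manifolds of fixed rank. So on each of these manifolds it is absolutely continuous. The zero sets of the two polynomials are null in each of them.
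\end{proof}

\begin{lemma}\label{coeff}
Let $Z \in \HH_0 \oplus \HH_1$ have all its derivatives in $L^{5/2}$, and write $Z = \int Z + \EE\phi$. For non-zero $\xi \in \ZZ^{mn}$,
\begin{equation}\label{coeff-formula}
\int_{\TT^{mn}} Z(u_x\ZZ^d) e(-\xi \cdot x)\,dx = \sum_{\substack{\ell \in \ZZ^m,\ q \in \ZZ^n \\ \ell q^T = \xi}} \widetilde{\phi}(\ell,q).
\end{equation}
Moreover, for all real $\ell \neq 0$, $q \neq 0$, all $\theta \in [2/5,3/5]$ and all multi-indices $\beta,\beta'$,
\begin{equation}\label{coeff-bound}
|\partial_\ell^\beta \partial_q^{\beta'} \widetilde{\phi}(\ell,q)| \leq C\, |\ell|^{-m\theta-|\beta|} |q|^{-n(1-\theta)-|\beta'|} \max_{\DD} \|\DD Z\|_{5/2},
\end{equation}
where $\DD$ runs over a finite set of $G_0$-derivatives that depends only on $m,n,\beta,\beta'$.
\end{lemma}

\begin{proof}
By interpolation $\EE_0$ is bounded on $L^{5/3}$, so its adjoint is bounded on $L^{5/2}$. Since $\EE_0^* \EE = 2c_d \mathcal{Z}$, we get $\|\phi\|_{5/2} \leq C\|\EE\phi\|_{5/2}$. Poisson summation gives $\EE\phi(\Lambda) = \EE\widehat{\phi}(\Lambda^*)$, where $\Lambda^*$ is the dual lattice. So for every $G_0$-derivative $\DD$,
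$$
\|\DD\phi\|_{5/2} + \|\widehat{\DD\phi}\|_{5/2} \leq C \|\DD Z\|_{5/2}.
$$

Each of the two norms on the left, by itself, bounds the distribution $\widetilde{\DD\phi}$ locally in a fixed Sobolev space of negative order. On the side of $\widetilde{\phi}$, the Lie algebra of $G_0$ acts by first order operators whose vector fields span the tangent space wherever $\ell \neq 0$ and $q \neq 0$. By Sobolev embedding, the derivatives of $\widetilde{\phi}$ on $\{|\ell|=|q|=1\}$ are bounded by $C\max_\DD\|\DD\phi\|_{5/2}$. They are also bounded by $C\max_\DD\|\widehat{\DD\phi}\|_{5/2}$.

Apply these two bounds to $\phi(v/K,Qq)$, where $K,Q>0$. This rescaling commutes with $G_0$. We obtain \eqref{coeff-bound} on $\{|\ell|=K,\ |q|=Q\}$ for $\theta = 3/5$ and $\theta = 2/5$ respectively, and hence for all $\theta$ in between.

For $\phi \in C_c^\infty(\RR^d \setminus\{0\})$, formula \eqref{coeff-formula} follows from \eqref{poisson}. Such $\phi$ form a dense $G$-invariant subspace, so they are dense in the space of smooth vectors. Both sides of \eqref{coeff-formula} are continuous on that space, by Sobolev embedding.
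\end{proof}

\subsection{The Decomposition}\label{sec-decomp}

Put $W_j(x) = \prod_{i \leq j} f_i(a_{R^i}u_x\ZZ^d)$. This is a function on $\TT^{mn}$, and the left side of \eqref{equi-eq} is $|\widehat{W_k}(\xi)|$. By the Leibniz rule, for every multi-index $\beta$ and every $A \geq 0$ there is a $C$ with
\begin{equation}\label{smooth}
|\partial^\beta W_j| \leq C^j R^{j|\beta|}, \qquad |\widehat{W_j}(\xi)| \leq C^j \br{\xi/R^j}^{-A}.
\end{equation}
In particular, Theorem \ref{equi} holds with $\eta = s$. So it is enough to \emph{assume that it holds for some $\eta>0$, and to prove it for $0.7\eta$.}

Let $N = |\xi|$. If $N \leq R^{0.7\eta k/s}$ or $N \geq R^{1.1k}$, the desired bound follows from \eqref{smooth}. So we assume
\begin{equation}\label{range}
R^{0.7\eta k/s} \leq N \leq R^{1.1k}.
\end{equation}
We may also assume that $N$ is large in terms of $R$. After relabelling rows and columns, $N = |\xi_{11}|$. Put
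$$
\kappa = 10^{-4}, \qquad j_0 = \lceil \kappa \log_R N \rceil, \qquad j_1 = \lfloor 0.6 \log_R N \rfloor, \qquad M = R^{j_0}.
$$
Then $N^\kappa \leq M \ll N^\kappa$ and $j_0 < j_1 \leq 0.66k$.

Define $Y_j \in \HH_2$ and $Z_j \in \HH_0 \oplus \HH_1$, for $j = j_1, j_1-1, \ldots, j_0$, by
$$
Y_{j_1} + Z_{j_1} = \prod_{i=j_1}^k \sa^{i-j_1} f_i, \qquad Y_j + Z_j = f_j \cdot \sa Y_{j+1}.
$$
Telescoping gives
\begin{equation}\label{decomp}
\widehat{W_k}(\xi) = I_* + \sum_{j=j_0}^{j_1} I_j,
\end{equation}
where
\begin{align*}
I_j &= \int_{\TT^{mn}} W_{j-1}(x)\, Z_j(a_{R^j}u_x\ZZ^d)\, e(-\xi\cdot x)\,dx, \\
I_* &= \int_{\TT^{mn}} W_{j_0-1}(x)\, Y_{j_0}(a_M u_x\ZZ^d)\, e(-\xi\cdot x)\,dx.
\end{align*}

The operator $\sa$ does not expand $P$-derivatives, and $\Pi$ commutes with all derivatives. So Lemma \ref{projection}(a) and the Leibniz rule give
\begin{equation}\label{P-smooth}
\|\DD Y_j\|_{5/2} + \|\DD Z_j\|_{5/2} \leq C^k \quad \text{for every $P$-derivative } \DD,
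\end{equation}
with $C$ depending on $\DD$. For an arbitrary derivative of order $r$, the bound is $C^k R^{rk}$.

\subsection{The Siegel Terms}

\begin{lemma}\label{siegel-terms}
For $j_0 \leq j \leq j_1$ and every $\epsilon>0$, we have $I_j \ll C^k R^{0.66\eta k} N^{-s+\epsilon}$.
\end{lemma}

\begin{proof}
It is enough to prove this with $O(\epsilon)$ in place of $\epsilon$. Call a quantity negligible if it is $O(C^kN^{-s})$.

Apply Lemma \ref{coeff} to $Z = \sa^j Z_j$. Since $\sa$ commutes with $G_0$, the maximum in \eqref{coeff-bound} is at most $C^k$. Also $Z(u_x\ZZ^d) \ll C^kN^{C}$, by Sobolev embedding and \eqref{range}. So by \eqref{smooth}, the zero Fourier coefficient of $Z(u_x\ZZ^d)$ contributes negligibly to $I_j$. What remains is
$$
\sum_{\ell \neq 0} \sum_{q \neq 0} \widetilde{\phi}(\ell,q)\, \widehat{W_{j-1}}(\xi - \ell q^T).
$$
By \eqref{smooth} again, the terms that violate
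\begin{equation}\label{near}
|\xi - \ell q^T| \leq N^{0.6+\epsilon}
\end{equation}
are negligible, even when summed in absolute value. Insert a smooth dyadic partition of unity $|\ell| \asymp K$, $|q| \asymp Q$. Only the $O(\log N)$ pieces with $KQ \asymp N$ matter. In such a piece, \eqref{near} forces $|\ell_1 q_1| \geq N/2$, so $|\ell_1| \asymp K$ and $|q_1| \asymp Q$.

\textbf{Case 1:} $K,Q \geq N^{0.4}$. With $\theta = n/d$, \eqref{coeff-bound} gives $\widetilde{\phi} \ll C^kN^{-s}$. Let $1 \leq \rho \leq N^{0.6+\epsilon}$, and count the pairs with $|\xi - \ell q^T| \leq \rho$. By the divisor bound there are $O(N^\epsilon\rho)$ choices for $(\ell_1,q_1)$. The first column of $\xi$ then fixes $\ell$ up to $O(\rho/Q)$, and the first row fixes $q$ up to $O(\rho/K)$. So the count is
$$
\ll N^\epsilon H(\rho), \qquad H(\rho) = \rho \max\{1,\rho/Q\}^m \max\{1,\rho/K\}^n.
$$
Now $\log H$ is convex in $\log\rho$, and $H(1)=1$. By \eqref{s-bounds}, $H(N^{0.6}) \ll N^{0.6+0.2n} \leq N^{0.6s}$. So the count is $\ll N^{O(\epsilon)}\rho^s$. By our assumption, $\widehat{W_{j-1}}(\zeta) \ll C^kR^{0.66\eta k}\br{\zeta}^{-s}$. Summing over dyadic $\rho$ gives the claimed bound.

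\textbf{Case 2:} $K < N^{0.4}$ or $Q < N^{0.4}$. Take $\theta = 2/5$ in the first situation and $\theta = 3/5$ in the second. Either way,
$$
K^{-m\theta}Q^{-n(1-\theta)} \ll N^{-0.36m-0.16n} \leq N^{-0.255d}.
$$
Suppose $K < N^{0.4}$; the other situation is symmetric. Then \eqref{near} puts $\ell$ within $O(N^\epsilon)$ of the line through the first column of $\xi$. So only $O(N)$ vectors $\ell$ matter. Fix one, and let $\psi(q)$ be the dyadic piece of $\widetilde{\phi}(\ell,q)$. The sum over $q$ equals
$$
\int_{\TT^{mn}} W_{j-1}(x)\, e(-\xi\cdot x) \sum_{q} \psi(q)\, e(q \cdot x^T\ell)\,dx.
$$
The map $x \mapsto x^T\ell$ sends Haar measure on $\TT^{mn}$ to Haar measure on $\TT^n$. By \eqref{coeff-bound}, $\psi$ is smooth at scale $Q$. So by Poisson summation the inner sum has $L^1$ norm $O(C^kN^{-0.255d})$. The piece therefore contributes $O(C^kN^{1-0.255d})$, which is negligible because $s \leq d/4$.
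\end{proof}

\subsection{Spectral Gap Lemma}

We now show that $Y_{j_0}$ has little energy near rank one frequencies. Put $\alpha = 0.45$.

\begin{lemma}\label{hardy}
Take a tempered unitary representation of $\SL_2(\RR)$. Let $2\pi\mathrm{i}t$ and $S$ be the generators of the upper and lower unipotent subgroups. For all $v$ in the domain of $S$ and all $R \geq 1$,
$$
\|\br{Rt}^{-\alpha} v\| \leq C R^{-\alpha} \big( \|\br{t}^{-\alpha}v\| + \|\br{t}^{-\alpha}Sv\| \big),
$$
where $C$ is absolute.
\end{lemma}

\begin{proof}
We may assume that the representation is irreducible and $v$ is smooth. Use the Kirillov model. This is $L^2(dt/|t|)$ on one or both half-lines, with $t$ acting by multiplication and the diagonal group by dilations. The Casimir relation reads
$$
2\pi\mathrm{i}t\, S = \nu^2 - (t\partial_t - 1/2)^2.
$$
By temperedness, $\nu \in \mathrm{i}\RR$ or $\nu \in \{1/2, 1, 3/2, \ldots\}$.

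On $|t| \geq 1$ the claim is trivial. For $u>0$, put $w(u) = v(\pm e^{-u})$. Then
$$
(\partial_u + 1/2 - \nu)(\partial_u + 1/2 + \nu)\,w = e^{-u} g, \qquad |g(u)| = 2\pi|Sv(\pm e^{-u})|.
$$
It is enough to show that $\|e^{\alpha u}w\|_2 \leq C(\|w\|_2 + \|g\|_2)$ in $L^2(0,\infty)$, uniformly in $\nu$.

The operator $\partial_u + \lambda$ has a right inverse with kernel $\pm e^{-\lambda(u-u')}$. We integrate over $u' \in (0,u)$ if $\operatorname{Re}\lambda \geq 1/2$, and over $u' \in (u,\infty)$ if $\lambda \leq 0$. Since $0<\alpha<1/2$, Young's inequality shows that it is uniformly bounded on $e^{-\alpha u}L^2$. Hence $w = w_0 + w_1$, where $\|e^{\alpha u}w_0\|_2 \leq C\|g\|_2$ and $w_1 \in L^2$ solves the homogeneous equation. It remains to show that $\|e^{\alpha u}w_1\|_2 \leq C\|w_1\|_2$.

If $\nu \geq 1/2$, then $w_1$ is a multiple of $e^{-(1/2+\nu)u}$, and this is clear. If $\nu \in \mathrm{i}\RR$, then $w_1 = e^{-u/2}h$, where
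$$
h(u+1)+h(u-1) = 2\cosh(\nu)\,h(u), \qquad -1 \leq \cosh\nu \leq 1.
$$
Solving this recurrence gives $\|h\|_{L^2(i,i+1)} \leq C(1+i)\|h\|_{L^2(0,2)}$ for all integers $i \geq 0$. Since $\alpha<1/2$, the bound follows.
\end{proof}

For $\zeta \in \RR^{mn}$ with $\zeta_{11} \neq 0$, define
$$
t_i(\zeta) = \zeta_{ii} - \frac{\zeta_{i1}\zeta_{1i}}{\zeta_{11}} \quad (2 \leq i \leq m), \qquad \omega(\zeta) = \prod_{i=2}^m \br{t_i(\zeta)}^{-\alpha}.
$$
The $t_i$ vanish on matrices of rank one. Write $\bar{i} = m+i$, so that $E_{a\bar{b}}$ acts as $2\pi\mathrm{i}\zz_{ab}$. Put
$$
E = E_{1\bar{1}}, \qquad F_i = E_{\bar{i}i}, \qquad A_i = E_{1i}, \qquad B_i = E_{\bar{i}\bar{1}}, \qquad S_i = F_i - E^{-1}A_iB_i.
$$
The operators $E,F_i,A_i,B_i$ all commute. The $A_i$ and $B_i$ are $G_0$-derivatives, and the $F_i$ are $P$-derivatives. For $I \subseteq \{2,\ldots,m\}$, write $F_I = \prod_{i \in I}F_i$ and $S_I = \prod_{i\in I}S_i$.

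\begin{lemma}\label{one-step}
Let $\mathcal{C} \subset \RR^{mn}$ be a Borel set, defined by conditions on the first row and first column, on which $|\zeta_{11}|$ is bounded below. For every smooth vector $v \in \HH_2$ and every $I \subseteq \{2,\ldots,m\}$,
$$
\|\one_{\mathcal{C}}(\zz)\,\omega(R\zz)\, v\| \leq C R^{-\alpha(m-1-|I|)} \sum_{J \cap I = \emptyset} \|(\one_{\mathcal{C}}\omega)(\zz)\, S_J v\|,
$$
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $G' \cong \SL_{d-2}(\RR)$ act on the coordinates other than $1$ and $\bar{1}$. It normalizes the Heisenberg group $\mathsf{H}$ generated by the $E_{1b}$ and $E_{a\bar{1}}$, whose center is generated by $E$. By Lemma \ref{projection}(b), the center has no fixed vector in $\HH_2$. So by the Stone--von Neumann theorem, $\HH_2$ is a direct integral of multiples of Schr\"odinger representations of $\mathsf{H}$ on $L^2(\RR^{d-2})$.

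Linear changes of variable on $\RR^{d-2}$ define a representation $\varpi$ of $G'$ on $\HH_2$. It lies in the von Neumann algebra generated by $\mathsf{H}$, and it conjugates $\mathsf{H}$ exactly as $G'$ does. Hence $\tau(g) = g\,\varpi(g)^{-1}$ commutes with $\mathsf{H}$ and with $\varpi$, and $\tau$ is a unitary representation of $G'$.

Under $\varpi$, the element $E_{ab}$ generates a shear, and acts as $E^{-1}E_{a\bar{1}}E_{1b}$. So under $\tau$, the elements $E_{i\bar{i}}$ and $E_{\bar{i}i}$ act as $2\pi\mathrm{i}\,t_i(\zz)$ and $S_i$. By Lemma \ref{projection}(b), $t_2(\zz)$ has trivial kernel, so $\tau$ has no invariant vector. A unitary representation of $\SL_r(\RR)$, $r \geq 3$, without invariant vectors is tempered on every coordinate copy of $\SL_2(\RR)$ \cite[Chapter V]{HT}.

The copies of $\SL_2(\RR)$ on the coordinates $\{i,\bar{i}\}$ commute with each other, and under $\tau$ they commute with $\one_{\mathcal{C}}(\zz)$. Apply Lemma \ref{hardy} successively for each $i \notin I$. For $i \in I$, use $\br{Rt_i}^{-\alpha} \leq \br{t_i}^{-\alpha}$.
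\end{proof}

For $j_0 \leq j \leq j_1$, define
$$
\mathcal{C}_j = \Big\{ \zeta : |R^j\zeta_{ab} - \xi_{ab}| \leq \frac{N}{4}\Big(1+\frac{j}{j_1}\Big) \text{ whenever } a=1 \text{ or } b=1 \Big\}.
$$

\begin{lemma}\label{gap}
For every $P$-derivative $\DD$,
$$
\|(\one_{\mathcal{C}_{j_0}}\omega)(\zz)\, \DD Y_{j_0}\| \ll C^k (M/N^{0.6})^{\alpha(m-1)}.
$$
\end{lemma}

\begin{proof}
Let $r$ be the order of $\DD$. By the Leibniz rule, $\DD Y_{j_0}$ is a sum of $k^r$ functions built like $Y_{j_0}$, with some of the $f_i$ replaced by derivatives and with coefficients at most $1$. After enlarging the bounded family, we may assume $\DD = 1$.

Define
$$
[Y]_{\mathcal{C}} = \sum_{I} \sum_{\mathcal{M}} \|(\one_{\mathcal{C}}\omega)(\zz)\, F_I \mathcal{M} Y\|,
$$
where $\mathcal{M}$ runs over the monomials of degree at most $10m$ in the operators $N^{-0.2}A_i$ and $N^{-0.2}B_i$. Let $j_0 \leq j < j_1$. We compare $Y_j$ with $Y_{j+1}$ in two steps.

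\textbf{Multiplication.} The set $R\,\mathcal{C}_{j+1}$ is convex and contains $\mathcal{C}_j$. On it, the entries in the first row and column are at most $3|\zeta_{11}|$. So the $t_i$ are Lipschitz there, with an absolute constant. The distance from $\mathcal{C}_j$ to the complement of $R\,\mathcal{C}_{j+1}$ is $N/(4j_1R^j) \geq N^{0.2}$. So Lemma \ref{mult} applies with $A = 10m$ and
$$
\omega_1 = \one_{\mathcal{C}_j}\omega, \qquad \omega_2 = C(\one_{R\mathcal{C}_{j+1}}\omega + N^{-2m}).
$$
The projection $1-\Pi$ commutes with all the operators in the definition of $[\,\cdot\,]_{\mathcal{C}}$. By the Leibniz rule and \eqref{P-smooth},
$$
[Y_j]_{\mathcal{C}_j} \leq [f_j \cdot \sa Y_{j+1}]_{\mathcal{C}_j} \leq C\,[\sa Y_{j+1}]_{R\mathcal{C}_{j+1}} + C^kN^{-2m}.
$$

\textbf{Dilation.} We have $F_I\mathcal{M}\sa = R^{-|I|}\sa F_I\mathcal{M}$. By \eqref{dilate} and Lemma \ref{one-step},
\begin{align*}
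\|(\one_{R\mathcal{C}_{j+1}}\omega)(\zz) F_I\mathcal{M}\sa Y_{j+1}\|
&= R^{-|I|} \|\one_{\mathcal{C}_{j+1}}(\zz)\,\omega(R\zz) F_I\mathcal{M}Y_{j+1}\| \\
&\leq CR^{-\alpha(m-1)} \sum_{J \cap I = \emptyset} \|(\one_{\mathcal{C}_{j+1}}\omega)(\zz) S_JF_I\mathcal{M}Y_{j+1}\|.
\end{align*}
Expand $S_J$, and note that $|\zeta_{11}| \geq N^{0.4}/2$ on $\mathcal{C}_{j+1}$. Each resulting term is bounded by one of the form $\|(\one_{\mathcal{C}_{j+1}}\omega)(\zz) F_{I'}\mathcal{M}'Y_{j+1}\|$, with $\mathcal{M}'$ of degree at most $12m$. If the degree exceeds $10m$, the term is at most $C^kN^{-2m}$, by \eqref{P-smooth}.

Together the two steps give
$$
[Y_j]_{\mathcal{C}_j} \leq CR^{-\alpha(m-1)} [Y_{j+1}]_{\mathcal{C}_{j+1}} + C^kN^{-2m}.
$$
Iterate this, starting from $[Y_{j_1}]_{\mathcal{C}_{j_1}} \leq C^k$. Since $R^{j_1-j_0} \gg N^{0.6}/M$, the lemma follows.
\end{proof}

\subsection{Poincar\'e Series Lemma}

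We begin with a piece of linear algebra. Spaces of matrices carry the Hilbert--Schmidt norm $|\cdot|_2$.

\begin{lemma}\label{hessian}
Let $V,\Xi$ be real $n \times m$ matrices with $\sigma_1(V) \leq 1$ and $\sigma_{m'}(V) \geq \delta>0$, where $m' \geq 1000$. Define $T(X) = VX\Xi + \Xi XV$ for $X \in \RR^{mn}$.
\begin{enumerate}[(a)]
\item Let $i \in \{1,2\}$ and suppose $\sigma_{500}(\Xi) \leq \delta\sigma_i(\Xi)/4$. Then at least $2i(m'-1000)$ singular values of $T$ are $\geq \delta\sigma_i(\Xi)/2$.
\item At least $60m'$ singular values of $T$ are $\geq \delta^2\sigma_{500}(\Xi)/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Xi = \sum_l \sigma_l w_l v_l^T$ be a singular value decomposition. Let $\Xi_0$ be the sum of its first $500$ terms, and let $T_0$ be the corresponding map. Then $T-T_0$ has norm at most $2\sigma_{500} \leq \delta\sigma_i/2$.

Choose subspaces $\mathcal{U} \subset \RR^m$ and $\mathcal{U}' \subset \RR^n$, of dimension at least $m'-1000$, such that
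$$
|Vy|_2 \geq \delta|y|_2, \quad y \perp v_l, \quad Vy \perp w_l, \qquad |V^Ty'|_2 \geq \delta|y'|_2, \quad y' \perp w_l
$$
for all $y \in \mathcal{U}$, $y' \in \mathcal{U}'$ and $l \leq 500$. Let $X = \sum_{l \leq i} (y_l w_l^T + v_l y_l'^T)$ with $y_l \in \mathcal{U}$ and $y_l' \in \mathcal{U}'$. Then
$$
T_0(X) = \sum_{l \leq i} \sigma_l\, (Vy_l\, v_l^T + w_l\, y_l'^TV).
$$
In both sums all $2i$ terms are orthogonal. So $|T_0X|_2 \geq \delta\sigma_i|X|_2$ on a space of dimension at least $2i(m'-1000)$.

(b) Make orthogonal changes of basis and append zero columns, so that $V$ and $\Xi$ are $n \times n$ and $V$ is diagonal with $0 \leq V \leq 1$. Allow complex $X$. None of this changes the non-zero singular values of $T$.

Put $\sigma = \sigma_{500}(\Xi)$, and write $\Xi = H_1 + \mathrm{i}H_2$ with $H_1,H_2$ Hermitian. By Weyl's inequality, some $H \in \{\pm H_1, \pm H_2\}$ satisfies $H \geq \sigma/2$ on a subspace $\mathcal{U}$ of dimension $125$. The form
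$$
\mathcal{Q}(X) = \tr(X^*VXH) + \tr(X^*HXV)
$$
is, up to sign, the real or imaginary part of $\tr(X^*T(X))$. So $|\mathcal{Q}(X)| \leq |TX|_2|X|_2$.

There is a subspace of dimension $m'$ on which $V \geq \delta$. It contains a subspace $\mathcal{U}'$ of dimension at least $m'/2$ on which the form $H$ is either $\geq -\delta\sigma/4$ or $\leq -\delta\sigma/4$. In the first case, take $X$ with range in $\mathcal{U}$ and with the range of $X^*$ in $\mathcal{U}'$. Then $\mathcal{Q}(X) \geq (\delta\sigma/2 - \delta\sigma/4)|X|_2^2$. In the second case, take both ranges in $\mathcal{U}'$. Then $\mathcal{Q}(X) \leq -(\delta^2\sigma/2)|X|_2^2$. In each case these $X$ form a space of dimension at least $60m'$.
\end{proof}

Fix a small $c>0$, depending only on $m$ and $n$. Let $\mathcal{O}_0$ be the set of matrices $g\xi g'/M$, where $g \in \GL_m(\RR)$ and $g' \in \GL_n(\RR)$ are within $c$ of the identity. Let $\mathcal{O}$ be the $N^{1/2}$-neighborhood of $\mathcal{O}_0$. We take $c$ small enough that $\mathcal{O} \subset \mathcal{C}_{j_0}$.

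\begin{lemma}\label{poincare}
Put $\lambda = 0.529$ if $\sigma_2(\xi) \geq N^{0.53}$, and $\lambda = 0.499$ otherwise. Then
$$
I_* \ll C^k N^{-\lambda m} \max_{\DD} \|\one_{\mathcal{O}}(\zz)\, \DD Y_{j_0}\| + C^kN^{-m},
$$
where $\DD$ runs over a finite set of $P$-derivatives that depends only on $m$ and $n$.
\end{lemma}

\begin{proof}
Fix an integer $r \geq 2mn/\kappa$. We will use non-stationary phase in the following form. Let $\psi$ have support of bounded diameter, and let its derivatives of order $i \leq r$ be $O(N^{(1/2-\kappa)i})$. Suppose that on this support $\Phi$ has derivatives of orders $2,\ldots,r+1$ that are $O(N^{1-\kappa})$, and that $|\nabla\Phi| \geq \Delta \gg N^{1/2}$. Integrating by parts $r$ times gives
\begin{equation}\label{nonstat}
\int \psi\, e(\Phi) \ll (N^{1/2-\kappa}/\Delta)^r \ll \Delta^{-4mn}.
\end{equation}

\textbf{Step 1: Unfolding.} A parametrix for a high power of the Laplacian on $P$ expresses any smooth function $Y(\Lambda)$ as a finite sum of terms $\int_P \beta(h)\, \DD Y(h\Lambda)\,dh$. Here $\DD$ is a $P$-derivative, and $\beta$ is a real $C^r$ function supported as close to the identity as we wish. Choose a real $\chi \in C_c^\infty(\RR^{mn})$ whose integer translates sum to $1$, and put $w = \chi W_{j_0-1}$. For each $\beta$, define
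$$
F(ha_Mu_x) = M^{-mn}\beta(h)\,w(x)\,e(\xi\cdot x), \qquad \PP(g\Gamma) = \sum_{\gamma \in \Gamma} F(g\gamma),
$$
with $F=0$ elsewhere on $G$. In these coordinates, Haar measure on $G$ is $M^{mn}\,dh\,dx$ for a suitable left Haar measure $dh$. So $I_*$ is a finite sum of inner products $\langle \DD Y_{j_0}, \PP \rangle$. By \eqref{P-smooth}, it is enough to prove
\begin{equation}\label{P-goal}
\|\PP\| \ll C^kN^{-\lambda m}, \qquad \|(1-\one_{\mathcal{O}}(\zz))\PP\| \ll C^kN^{-m}.
\end{equation}

\textbf{Step 2: Counting.} Write $\gamma = \left(\begin{smallmatrix} \gamma_1 & \gamma_2 \\ \gamma_3 & \gamma_4 \end{smallmatrix}\right)$. When $g_1 = \gamma_1 + x\gamma_3$ is invertible,
\begin{equation}\label{bruhat}
u_x\gamma = \begin{pmatrix} g_1 & 0 \\ \gamma_3 & g_2 \end{pmatrix} u_{x'}, \qquad x' = g_1^{-1}(\gamma_2 + x\gamma_4), \quad g_2 = \gamma_4 - \gamma_3x'.
\end{equation}
Put $V = \gamma_3/M$. Replacing $x$ by $x + X/M$ changes $Mx'$ by
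\begin{equation}\label{taylor}
(g_1 + XV)^{-1}Xg_2 = g_1^{-1}Xg_2 - g_1^{-1}XVg_1^{-1}Xg_2 + \cdots.
\end{equation}
Unfolding once more,
$$
\|\PP\|^2 = M^{-mn} \sum_{\gamma \in \Gamma} \int b(g_1,V,g_2)\, w(x)\,w(x')\, e(\xi\cdot(x'-x))\,dx,
$$
where $b$ is a fixed $C^r$ function supported near $(I_m,0,I_n)$.

Split the integral smoothly into $O(M^{mn})$ cubes whose side is a small multiple of $1/M$. If $\gamma$ contributes on a cube, then $\sigma_1(V) \leq 1$, and $g_1^{\pm1}$, $g_2^{\pm1}$, $x'$ are bounded on the whole cube.

For a given cube and a given $\gamma_3$, only $O(1)$ elements $\gamma$ contribute. Indeed, there are $O(1)$ choices of $\gamma_1$, since $g_1$ is bounded. If $\gamma$ and $\widetilde{\gamma}$ share $\gamma_1$ and $\gamma_3$, then \eqref{bruhat} shows that
$$
\gamma^{-1}\widetilde{\gamma} = u_{-x'}\operatorname{diag}(I_m, g_2^{-1}\widetilde{g}_2)\,u_{\widetilde{x}'}
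$$
is a bounded integer matrix.

Rescale each cube by $M$. The amplitude then has $C^r$ norm $O(C^k)$, by \eqref{smooth} and \eqref{taylor}. The phase $\Phi$ has derivatives $O(N/M)$. Let $J(\gamma_3)$ be the largest modulus of the resulting integrals, over all cubes and all $\gamma$ with this $\gamma_3$. Then
\begin{equation}\label{average}
\|\PP\|^2 \ll M^{-mn} \sum_{|\gamma_3| \leq M} J(\gamma_3).
\end{equation}

Let $m' = \lfloor (1-\kappa)m \rfloor$. If $\sigma_{m'}(\gamma_3)<1$, then $\gamma_3$ is within $O(1)$ of the variety of matrices of rank less than $m'$. This variety has codimension at least $\kappa^2m^2$. By the volume bound for neighborhoods of varieties \cite{W}, there are $O(M^{mn-\kappa^2m^2})$ such $\gamma_3$. Since $m \geq m_0$, they contribute $O(C^kN^{-2m})$ to \eqref{average}.

\textbf{Step 3: Stationary phase.} Now let $\sigma_{m'}(V) \geq 1/M$. Multiply the amplitude by a smooth cutoff function of $N^{-1/2}\nabla\Phi$ and use \eqref{nonstat}. This bounds the integral by $O(C^k(|\Omega| + N^{-2m}))$, where $\Omega$ is the part of the rescaled cube on which $|\nabla\Phi| \leq N^{1/2}$.

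The graph of $N^{-1/2}\nabla\Phi$ over $\Omega$ has bounded diameter and lies in an $mn$-dimensional variety of bounded degree. So it has bounded area, by the Cauchy--Crofton formula. By the area formula,
\begin{equation}\label{sublevel}
|\Omega| \ll \sup_{\Omega}\ \prod_i \max\{1,\ N^{-1/2}\sigma_i(\operatorname{Hess}\Phi)\}^{-1}.
\end{equation}
By \eqref{taylor}, after the substitution $X \mapsto g_1X$ the quadratic term of $\Phi$ is $-\tr(\Xi XVX)$, where $\Xi = g_2\xi^T/M$. So the singular values of $\operatorname{Hess}\Phi$ are comparable to those of the map $T$ in Lemma \ref{hessian}. We have $\delta = 1/M$ and $\sigma_i(\Xi) \asymp \sigma_i(\xi)/M$. There are three cases.
\begin{itemize}
\item If $\sigma_{500}(\xi) \geq N^{0.52}$, then (b) and \eqref{sublevel} give
$|\Omega| \ll N^{-60m'(0.02-3\kappa)}$.
\item If $\sigma_{500}(\xi) < N^{0.52}$, then (a) with $i=1$ gives
$|\Omega| \ll N^{-2(m'-1000)(0.5-3\kappa)}$.
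\item If in addition $\sigma_2(\xi) \geq N^{0.53}$, then (a) with $i=1$ and $i=2$ gives
$$
|\Omega| \ll N^{-2(m'-1000)(0.5-3\kappa)}\, N^{-2(m'-1000)(0.03-3\kappa)}.
$$
\end{itemize}
Thus $|\Omega| \ll N^{-2\lambda m}$ in all cases. This proves the first bound in \eqref{P-goal}.

\textbf{Step 4: Frequencies of $\PP$.} Let $\rho \geq 0$ be a smooth bump function with small support around $0 \in \RR^{mn}$, so that $|\widehat{\rho}| \gg 1$ on the unit cube. Let $\zeta$ be at distance $\Delta \geq N^{1/2}/2$ from $\mathcal{O}_0$, and consider
$$
\int \rho(y)\,F(u_yg)\,e(-\zeta\cdot y)\,dy.
$$
This vanishes unless $g = ha_Mu_x$ with $h$ near the identity and $x$ bounded. Write $u_yh = h'u_{y'}$ as in \eqref{bruhat}, so that $u_yg = h'a_Mu_{x+y'/M}$. Then $F(u_yg)$ is $e(\xi\cdot y'/M)$ times an amplitude of $C^r$ norm $O(C^kM^{-mn})$. By the linear term of \eqref{taylor}, the $y$-gradient of $\xi\cdot y'/M$ lies in $\mathcal{O}_0$. So by \eqref{nonstat} the integral is $O(C^kM^{-mn}\Delta^{-4mn})$.

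By the counting in Step 2, it is non-zero for only $O(M^{mn})$ elements $g$ of any coset of $\Gamma$. Summing over the coset gives
$$
\|\widehat{\rho}(\zeta - \zz)\PP\| \ll C^k\Delta^{-4mn}.
$$
Square this and integrate over all such $\zeta$. The second bound in \eqref{P-goal} follows.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}

If $\sigma_2(\xi) \geq N^{0.53}$, then Lemma \ref{poincare} and \eqref{P-smooth} give $I_* \ll C^kN^{-0.529m}$.

Suppose instead that $\sigma_2(\xi) < N^{0.53}$. Every $\zeta \in \mathcal{O}$ has $|\zeta_{11}| \asymp \sigma_1(\zeta)$ and $\sigma_2(\zeta) \ll N^{0.53}/M$. The $2 \times 2$ minors of $\zeta$ are at most $\sigma_1(\zeta)\sigma_2(\zeta)$, so $t_i(\zeta) \ll N^{0.53}/M$. Thus $\omega \gg (M/N^{0.53})^{\alpha(m-1)}$ on $\mathcal{O}$. Lemma \ref{gap} now gives
$$
\|\one_{\mathcal{O}}(\zz)\,\DD Y_{j_0}\| \ll C^kN^{-0.07\alpha(m-1)} \leq C^kN^{-0.03m}.
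$$
So Lemma \ref{poincare} gives $I_* \ll C^kN^{-0.529m}$ in this case too.

By \eqref{s-bounds}, $I_* \ll C^kN^{-s}$. With \eqref{decomp} and Lemma \ref{siegel-terms}, we get
$$
\widehat{W_k}(\xi) \ll C^kR^{0.66\eta k}N^{-s+\epsilon}.
$$
For $\epsilon = \eta/30$, \eqref{range} gives $N^\epsilon \leq R^{0.04\eta k}$. This proves \eqref{equi-eq} with $0.7\eta$ in place of $\eta$, as required in Subsection \ref{sec-decomp}. \qed

\subsection{The Measure $\mu$}

We use a smooth version of the construction of bounded orbits by Kleinbock and Margulis \cite{KM}. Fix non-negative functions $f \in C_c^\infty(\XX)$ and $\chi \in C_c^\infty([-1,1]^{mn})$, both of integral $1$. Put
$$
f_R(\Lambda) = \int \chi(y)\,f(a_Ru_y\Lambda)\,dy.
$$
Expanding horospheres equidistribute: $f_R \to 1$ uniformly on compact sets as $R \to \infty$ \cite[Section 2]{KM}. So for large $R$ we have $f_R \geq 1/2$ on the support of $f$.

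The derivatives of $f_R$ are bounded uniformly in $R$. To see this, let $g$ be near the identity, write $u_yg = hu_{y'}$ with $h \in P$, and use $y'$ as the variable of integration in $f_R(g\Lambda)$. Conjugation by $a_R$ does not expand $P$, so the integrand has bounded derivatives in $g$. Hence $f$ and the functions
$$
\Lambda \mapsto (f/f_R)(u_{-z}\Lambda), \qquad |z| \leq 2, \quad R \text{ large},
$$
form a single bounded family $\mathcal{F}$.

Define a Markov chain on $\TT^{mn}$. Let $x_1$ have density $c_Rf(a_Ru_x\ZZ^d)$, where $c_R$ is a normalizing constant. Given $x_j$, put $\Lambda_j = a_{R^j}u_{x_j}\ZZ^d$, choose $y_j$ with density
$$
\chi(y)\,f(a_Ru_y\Lambda_j)/f_R(\Lambda_j),
$$
and set $x_{j+1} = x_j + R^{-j}y_j$. Every $\Lambda_j$ lies in the support of $f$, so the chain is well defined. Let $\mu_0$ be the law of $x_\infty = \lim x_j$.

We have $|x_\infty - x_j| \leq 2R^{-j}$. So for all $x$ in the support of $\mu_0$ and all $j$, the lattice $a_{R^j}u_x\ZZ^d$ lies in a fixed compact set. By Dani's theorem, this support consists of badly approximable matrices.

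The density of $x_k$ at $x$ is
$$
c_R \int \Big( \prod_{j<k} (f/f_R)(u_{-z_j}a_{R^j}u_x\ZZ^d) \Big) f(a_{R^k}u_x\ZZ^d) \prod_{j<k}\chi(y_j)\,dy_j,
\qquad z_j = \sum_{i=j}^{k-1}R^{j-i}y_i.
$$
Since $|z_j| \leq 2$, this is $c_R$ times an average of products to which Theorem \ref{equi} applies. Therefore, for all $k$ and all non-zero $\xi \in \ZZ^{mn}$,
$$
|\widehat{\mu_0}(\xi)| \ll C^kR^{\eta k}|\xi|^{-s} + |\xi|R^{-k}.
$$
Take $\eta = \epsilon/(2s+2)$. The constant $C$ depends on $\eta$ and $\mathcal{F}$ but not on $R$, so we can fix $R$ with $C \leq R^\eta$. Choosing $k$ with $R^k \asymp |\xi|^{s+1}$ gives $|\widehat{\mu_0}(\xi)| \ll |\xi|^{-s+\epsilon}$.

Finally, extend $\mu_0$ periodically to $\RR^{mn}$. Multiply it by a non-negative $\psi \in C_c^\infty(\RR^{mn})$, normalized so that the result $\mu$ is a probability measure. Its support is a compact subset of $\Bad(m,n)$, and for all $\xi \in \RR^{mn}$,
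$$
\widehat{\mu}(\xi) = \sum_{\zeta \in \ZZ^{mn}} \widehat{\mu_0}(\zeta)\,\widehat{\psi}(\xi-\zeta) \ll \br{\xi}^{-s+\epsilon}.
$$
This proves Proposition \ref{lower}, and with it Theorem \ref{main}. \qed

\end{document}
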